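\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\codim}{codim}
\numberwithin{equation}{section}

\begin{document}

\title{Exact Lagrangians in Milnor fibers and uniruled affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Milnor fiber of an isolated weighted homogeneous hypersurface singularity, of any dimension at least two, contains an exact Lagrangian torus if and only if the singularity is not rational. The obstruction applies to all aspherical Lagrangians, and it holds more generally in every smooth affine complete intersection that is covered by polynomial curves.
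\end{abstract}

\maketitle

\section{Introduction}

The Milnor fiber of an isolated hypersurface singularity is a Liouville domain, and its vanishing cycles supply it with exact Lagrangian spheres. It is much harder to tell which other closed manifolds occur as exact Lagrangians, and the first test case is the torus. For surface singularities the answer is known. Ritter \cite{Rit} showed that the orientable exact Lagrangians in the Milnor fiber of a simple singularity are spheres, and Keating \cite{Kea} constructed an exact torus in the Milnor fiber of every other singularity.

In higher dimensions, aspherical exact Lagrangians have been excluded in particular families by means of symplectic cohomology. The dilations of Seidel and Solomon \cite{SS,Sei} apply when the Hessian of the singularity has rank at least three. The higher dilations of Zhou \cite{Zhou} and Li \cite{Li1} apply to Fermat singularities of low degree, and Li \cite{Li2} has also treated the singularities $xy+p$ with $p$ of Brieskorn type. Following \cite{Zhou,Li1}, one expects higher dilations to exist on affine varieties of log Kodaira dimension $-\infty$. This would exclude aspherical exact Lagrangians from every affine variety covered by polynomial curves. To our knowledge, even the case of a torus in the Milnor fiber of a general Brieskorn singularity has been open. In this paper we prove the predicted statement about Lagrangians for all complete intersections. We do not construct dilations, and the proof uses no Floer homology.

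All Lagrangians below are closed and connected. The \emph{oriented cover} of a manifold is the manifold itself if it is orientable, and its orientation double cover otherwise. Our obstruction applies to the following class.

\begin{definition}
A closed connected $n$-manifold $L$ is \emph{spin essential} if $w_2(L)$ vanishes on $\pi_2(L)$, and the fundamental class of its oriented cover $L'$ has nonzero image in $H_n(B\pi_1(L');\Q)$.
\end{definition}

Every aspherical manifold is spin essential, whether or not it is orientable or spin. So is the connected sum of an orientable aspherical manifold with a spin manifold.

Let $f\in\C[x_0,\dots,x_n]$, $n\geq 2$, be weighted homogeneous of degree $d$ for positive integer weights $w_0,\dots,w_n$, with an isolated critical point at the origin. Put
\[
\kappa=w_0+\dots+w_n-d.
\]
The singularity is rational exactly when $\kappa>0$ \cite{Fl}.

\begin{theorem}\label{main}
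If $\kappa>0$, the Milnor fiber of $f$ contains no spin essential exact Lagrangian. If $\kappa\leq 0$, it contains an exact Lagrangian torus.
\end{theorem}

In particular, the Milnor fiber of $x_0^{a_0}+\dots+x_n^{a_n}$ contains an exact torus if and only if $\sum 1/a_i\leq 1$. For instance, there is one for the exponents $(2,3,7,42)$ and none for $(2,3,7,41)$. The existence half of the theorem is elementary and is probably known to experts; the substance lies in the other half.

The number $\kappa$ also appears in the calculation by Haney and Mark \cite{HM} of the cylindrical contact homology of Brieskorn $3$-manifolds (see also \cite{KvK}). They take as their model the periodic Reeb flow given by the weighted circle action, and they measure all indices in one global trivialization. The index of a regular orbit is then $2\kappa$ times its multiplicity, with $\kappa<0$ in their case, and most differentials vanish for degree reasons.

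Our proof involves a similar index count when $\kappa>0$. Given an exact Lagrangian $L\subset\{f=1\}$, consider the holomorphic maps from $\{|z|\geq1\}$ to $\{f=1\}$ whose boundary is a contractible loop in $L$ and whose $i$th coordinate has a pole of order at most $w_i$ at infinity. The poles allow the map to be asymptotic to an orbit of the circle action, of period at most that of a regular orbit. These maps form a compact space of expected dimension $n+2\kappa$. The circle acts on it by rotating $z$, with fixed set $L$. If $L$ is spin essential, a top-degree class of $L$ extends equivariantly to the whole space. Its integral vanishes for degree reasons, while localization expresses the same integral as a nonzero multiple of $d!/\prod w_i!$.

The weights are needed only to produce polynomial curves, and the argument extends accordingly. By a \emph{smooth complete intersection} we mean a connected component $X$ of $F^{-1}(0)$, where $F:\C^N\to\C^r$ is a polynomial map with $0$ as a regular value and $r<N$. We call $X$ \emph{$\mathbb{A}^1$-uniruled} if a general point lies on a nonconstant polynomial curve $\C\to X$.

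\begin{theorem}\label{general}
Let $X$ be an $\mathbb{A}^1$-uniruled smooth complete intersection, and let $d\lambda$ be an exact symplectic form on $X$ taming the complex structure. Then every spin essential Lagrangian in $X$ bounds a nonconstant holomorphic disc. In particular it is not exact.
\end{theorem}

For $X=\C^n$ this is a case of Gromov's theorem \cite{Gr}. Several ideas in the proof have earlier sources. Loop space homology was used to obstruct Lagrangians by Viterbo \cite{Vit} and Fukaya \cite{Fuk}. Localization on spaces of polynomial loops, and the resulting ratio of factorials, come from Givental \cite{Giv}. That curves through a general point count positively is the principle behind the theorem of Koll\'ar and Ruan on uniruled projective varieties \cite{Kol}. Algebraic and symplectic uniruledness of affine varieties were compared by McLean \cite{McL}.

Section \ref{prelim} collects the facts we need about Liouville domains and equivariant cohomology. Section \ref{milnor} describes the Milnor fiber and constructs the tori. In Section \ref{discs} we set up the spaces of discs, compute their index, and finish the proof of Theorem \ref{main}; we also treat compound Du Val singularities there. Section \ref{uniruled} extends the argument to Theorem \ref{general}.

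\section{Symplectic and equivariant preliminaries}\label{prelim}

\subsection{Exact Lagrangians}
A Lagrangian $L$ in $(X,d\lambda)$ is \emph{exact} if $\lambda|_L$ is exact. If $d\lambda$ tames a complex structure, then every Lagrangian is totally real, and by Stokes' theorem an exact one bounds no nonconstant holomorphic disc. A strictly plurisubharmonic function $\rho$ gives such a form, $\lambda_\rho=-\frac14 d\rho\circ i$. For $\rho=|x|^2$ on $\C^{n+1}$ we get the standard form $\frac12\sum |x_j|^2d\theta_j$.

Deformation equivalent Liouville domains contain the same closed manifolds as exact Lagrangians. Indeed, their completions are exact symplectomorphic \cite[Proposition 11.8]{CE}, and the backward Liouville flow carries any exact Lagrangian in the completion to one in the domain.

\subsection{Equivariant cohomology}
Cohomology has rational coefficients. We write $H^*_{S^1}(\mathrm{pt})=\Q[\hbar]$, so that the representation $\C_m$ of weight $m$ has Euler class $m\hbar$. For a closed invariant subset $Y\subset U$ we abbreviate $H^*_{S^1}(U,U\setminus Y)$ to $H^*_{S^1}(U|Y)$. We use three standard facts.

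\begin{enumerate}
\item[(E1)] Let $\cN$ be an oriented finite-dimensional $S^1$-manifold, let $\cM\subset\cN$ be compact and invariant, and let $\theta\in H^p_{S^1}(\cN|\cM)$. Then $\int_\cN\theta$ is an element of $\Q[\hbar]$ of degree $p-\dim\cN$, and
\[
\int_\cN\theta=\int_{\cN^{S^1}}\frac{\theta}{e(\nu)},
\]
where $\nu$ is the normal bundle of the fixed set. This is the localization formula \cite{AB}. One reduces to a closed manifold by doubling a compact invariant neighborhood of $\cM$.

\item[(E2)] Let $U$ be a smooth variety with a $\C^*$-action, and $Z$ a closed invariant subvariety of pure codimension $c$. There is a fundamental class $[Z]\in H^{2c}_{S^1}(U|Z)$. Suppose $A\subset U$ is a smooth closed invariant subvariety and $Z\cap A$ has pure codimension $c$ in $A$. Then $[Z]|_A$ is a combination of the classes of the components of $Z\cap A$, with positive coefficients. See \cite[Sections 8.2 and 19.2]{Ful}. The equivariant statements follow from the ordinary ones because cohomology with supports in $Z$ vanishes below degree $2c$.

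\item[(E3)] Let $U$ be a representation of $\C^*$ with positive weights, and $Z\subset U$ a nonempty irreducible closed invariant subvariety of codimension $c$. Then the image of $[Z]$ in $H^{2c}_{S^1}(U)$ is a positive multiple of $\hbar^c$. Indeed, $Z$ degenerates to a nonzero effective sum of coordinate subspaces \cite[Section 8.5]{MiS}.
\end{enumerate}

Let $\Lambda_0L$ denote the space of contractible free loops in $L$, with the circle acting by rotation. It contains $L$ as the set of constant loops.

\begin{lemma}\label{extend}
Let $L$ be oriented and spin essential, of dimension $n$. There is a class $a\in H^n_{S^1}(\Lambda_0L)$ whose restriction to $H^*_{S^1}(L)=H^*(L)[\hbar]$ lies in $H^n(L)$ and is nonzero.
\end{lemma}

\begin{proof}
Let $\pi=\pi_1(L)$, and choose $a_0\in H^n(B\pi)$ pairing nontrivially with the image of $[L]$. The identity component of the based loop space of $B\pi$ is weakly contractible. Hence the equivariant inclusion $B\pi\to\Lambda_0B\pi$ is a weak equivalence, and it induces an isomorphism in equivariant cohomology. Thus $a_0\in H^*(B\pi)[\hbar]$ extends to a class on $\Lambda_0B\pi$. Pull this class back to $\Lambda_0L$.
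\end{proof}

\section{Milnor fibers and weighted circle actions}\label{milnor}

In this section $f$ is as in Theorem \ref{main}. We write $t\cdot x=(t^{w_0}x_0,\dots,t^{w_n}x_n)$, and $\BB\subset\C^{n+1}$ is the closed unit ball.

\subsection{The Milnor fiber}\label{fiber}
Let $\cP$ be the vector space of polynomials of weighted degree at most $d$. Let $\cP_0\subset\cP$ consist of the weighted homogeneous polynomials of degree $d$ with an isolated critical point. This is a Zariski open subset of a linear subspace, so it is connected.

For $h\in\cP_0$ the cone $h^{-1}(0)$ is invariant under $t\cdot x$, and so it is transverse to every sphere about the origin. If $g\in\cP$ is close to $h$ and has $0$ as a regular value, then $V_g=g^{-1}(0)\cap\BB$ is a Liouville domain for the standard form. By Sard's theorem, the $g$ for which $0$ is a critical value lie in a proper algebraic subset of $\cP$, which disconnects no connected open set. Hence all the domains $V_g$ obtained in this way, from all $h\in\cP_0$, are deformation equivalent. Taking $g=f-\epsilon$ shows that they represent the Milnor fiber of $f$.

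\subsection{Construction of tori}
The monomial $\Pi=x_0\cdots x_n$ has weighted degree $d+\kappa$, so it belongs to $\cP$ exactly when $\kappa\leq0$.

\begin{proposition}\label{torus}
If $\kappa\leq 0$, the Milnor fiber of $f$ contains an exact Lagrangian torus.
\end{proposition}

\begin{proof}
The torus $T=\{\Pi=1,\ |x_0|=\dots=|x_n|=1\}$ is an exact Lagrangian in $\{\Pi=1\}$, since the standard form restricts on it to $\frac12\sum d\theta_j=0$. Let $g=\Pi+\epsilon f-b$ with $(\epsilon,b)$ close to $(0,1)$. Near $T$, the hypersurface $g^{-1}(0)$ is the image of a fixed Weinstein neighborhood of $T$ under an embedding close to the inclusion. By Moser's argument we can adjust this embedding so that it is symplectic on a smaller fixed neighborhood. The two Liouville forms then differ by a small closed form. Translating the zero section by a small closed $1$-form cancels its periods, and gives an exact Lagrangian torus $T'\subset g^{-1}(0)$.

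The part $h$ of $g$ of weighted degree $d$ is $\epsilon f$ if $\kappa<0$, and $\Pi+\epsilon f$ if $\kappa=0$. In either case $h\in\cP_0$ for all but finitely many $\epsilon$. Fix such an $\epsilon$, and choose $b$ so that $0$ is a regular value of $g$. As $t\to0^+$, the polynomials $g_t(x)=t^dg(t^{-1}\cdot x)$ converge to $h$. So for small $t$ the domain $V_{g_t}$ represents the Milnor fiber, and the torus $t\cdot T'$ lies in $V_{g_t}\cap\{|x|^2<\frac12\}$. This torus is an exact Lagrangian for the potential $\rho_t(x)=|t^{-1}\cdot x|^2$.

Let $\rho$ be a regularized maximum of $\rho_t$ and $C(|x|^2-\frac12)$, with $C$ large. It is strictly plurisubharmonic, and it agrees with the first function near the torus and with the second near $\partial\BB$. The linear path from $\rho$ to $|x|^2$ is therefore a deformation of Liouville structures on $V_{g_t}$.
\end{proof}

\section{Spaces of discs and their indices}\label{discs}

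Let $X\subset F^{-1}(0)\subset\C^N$ be a smooth complete intersection, of dimension $n=N-r$. Since $X$ is affine and $dF$ is surjective along it, there is a polynomial $N\times r$ matrix $G$ with $dF\cdot G=I$ on $X$. Let $q\geq1$ bound the ordinary degrees of $F$ and $G$. Fix an exact symplectic form $d\lambda$ on $X$ taming the complex structure.

In Sections \ref{cpt}--\ref{loc} we assume that \emph{$L\subset X$ is a spin essential Lagrangian that bounds no nonconstant holomorphic disc in $X$}.

Loops are parametrized by $\{|z|=1\}$ and are of Sobolev class $H^1$. We write a loop in a complex vector space as a Fourier series $\gamma=\sum\gamma_mz^m$, and call the $\gamma_m$ its \emph{modes}. Rotation acts on $\gamma_m$ with weight $m$. Let $P_{>K}$ be the projection onto the modes with $m>K$.

\subsection{Compactness}\label{cpt}
For an integer $k\geq 0$, put
\[
\cM_k=\{\ell\in\Lambda_0L\ |\ P_{>k}\,\ell=0\}.
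\]

\begin{lemma}\label{compact}
The space $\cM_k$ is compact.
\end{lemma}

\begin{proof}
The Fourier series of $\ell\in\cM_k$ defines a continuous map $u:\{|z|\geq1\}\to\C^N$, holomorphic in the interior, with a pole of order at most $k$ at infinity. As $F\circ u$ vanishes on the unit circle, it vanishes identically, and $u$ takes values in $X$. Near the circle $u$ is of class $H^{3/2}\subset W^{1,4}$. Since $L$ is totally real, $u$ is smooth up to the boundary \cite[Appendix B.4]{MS}.

The maximum principle applied to $z^{-k}u$ gives $|u(z)|\leq|z|^k\max_L|x|$. By Cauchy's estimates, $du$ is uniformly bounded on $\{\frac32\leq|z|\leq2\}$. The form $\lambda|_L$ is closed and $\ell$ is contractible in $L$, so $\int\ell^*\lambda=0$. Therefore
\[
\int_{1\leq|z|\leq2}u^*d\lambda=\int_{|z|=2}u^*\lambda
\]
is uniformly bounded. Thus the restrictions of the maps $u$ to this annulus have bounded energy and lie in a fixed compact subset of $X$.

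Suppose their derivatives were unbounded. Rescaling would give a bounded nonconstant holomorphic map of finite energy, defined either on $\C$ or on a half-plane with boundary on $L$. The first case contradicts Liouville's theorem. In the second, removal of singularities gives a nonconstant disc with boundary on $L$, contrary to our assumption. So the derivatives are bounded, and every sequence has a subsequence converging smoothly near the unit circle; see \cite[Sections 4.1 and 4.2]{MS}. The conditions defining $\cM_k$ pass to the limit.
\end{proof}

From now on we replace $L$ by its oriented cover, which we regard as immersed in $X$, and we suppress the immersion from the notation. This replaces $\cM_k$ by a covering space with at most two sheets, so $\cM_k$ remains compact.

\subsection{A finite-dimensional model}
The equation defining $\cM_k$ is overdetermined, because $L$ has dimension $n$ and the equation takes values in $\C^N$. We correct this by letting the loops move off $X$.

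Let $D\subset\C^r$ be a small open ball about $0$. For $(p,\phi)\in L\times D$, let $y\in\C^r$ be the small solution of $F(p+G(p)y)=\phi$, and put
\[
\iota(p,\phi)=p+G(p)y.
\]
The map $\iota$ is smooth, it is holomorphic in $\phi$, and $F(\iota(p,\phi))=\phi$. Since $L$ is totally real, after shrinking $D$ the complex linear extension
\begin{equation}\label{iso}
d\iota:(T_pL\otimes\C)\oplus\C^r\longrightarrow\C^N
\end{equation}
is an isomorphism at every point of $L\times D$.

Fix an integer $M\geq0$. Let $\cL$ be the space of pairs $(\ell,\phi)$, where $\ell\in\Lambda_0L$ and $\phi$ is a loop in $D$ with $\phi_m=0$ for $m<-M$. This is a connected Hilbert manifold, and it contains $\cM_k$ as a set of pairs $(\ell,0)$. For $K\geq k$ we define a smooth equivariant map
\[
\Phi_K:\cL\to P_{>K}H^1(S^1,\C^N),\qquad \Phi_K(\ell,\phi)=P_{>K}\,\iota(\ell,\phi).
\]

\begin{lemma}\label{fredholm}
The map $\Phi_K$ is Fredholm, and its determinant line bundle is orientable.
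\end{lemma}

\begin{proof}
Choose a frame of $\ell^*TL$. A tangent vector to $\cL$ at $(\ell,\phi)$ is then a pair $(\eta,\psi)$, where $\eta$ is a loop in $\R^n$ and $\psi$ is a loop in $\C^r$ with no modes below $-M$. Write $\eta=\eta_0+\eta_++\bar\eta_+$, where $\eta_0\in\R^n$ and $\eta_+=P_{>0}\eta$. The derivative of $\Phi_K$ is
\[
(\eta_0,\eta_+,\psi)\longmapsto P_{>K}(E\eta_++E'\psi)+P_{>K}(E\eta_0+E\bar\eta_+),
\]
where $(E,E')$ is the loop in $GL_N(\C)$ representing \eqref{iso}.

The second term has finite rank when $E$ is a trigonometric polynomial. Since $H^1$ is a Banach algebra, it is compact in general. The first term is a complex linear operator in $(\eta_+,\psi)$. Up to finitely many modes it is the Toeplitz operator with invertible symbol $(E,E')$, so it is Fredholm.

Now take a loop in $\cL$. It defines a map $T^2\to L$ that is null-homotopic on one circle factor, and so factors up to homotopy through $S^2\vee S^1$. The pullback of $TL$ to $T^2$ is therefore oriented and has $w_2=0$. If $n\geq3$ this makes it trivial. If $n\leq2$ it is also trivial, because then $L$ is aspherical. So the frames can be chosen continuously around the loop. Deforming the compact term to zero, we obtain a loop of complex linear Fredholm operators, together with the fixed kernel summand $\R^n$. Its determinant line is orientable.
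\end{proof}

Let $\cN\subset\cL$ be the set of zeros of $\Phi_K$ at which the derivative is surjective.

\begin{proposition}\label{model}
Given $k$ and $M$, for all sufficiently large $K$ the space $\cN$ is an orientable smooth $S^1$-manifold containing $\cM_k$, and
\[
\dim\cN=n+2NK+2r(M+1).
\]
Its fixed set is $L\times D$, with normal bundle the trivial bundle with fiber
\begin{equation}\label{normal}
\bigoplus_{m=1}^K\C_m^N\ \oplus\ \bigoplus_{m=1}^M\C_{-m}^r .
\end{equation}
\end{proposition}

\begin{proof}
At a point of $\cM_k$, the derivative of $\Phi_k$ has closed image of finite codimension. Finitely many modes span a complement to this image, so the derivative of $\Phi_K$ is surjective for large $K$. Surjectivity is an open condition, and it persists when $K$ increases. By Lemma \ref{compact}, a single $K$ works for all of $\cM_k$.

By Lemma \ref{fredholm}, $\cN$ is an orientable manifold. Its dimension is the index of $\Phi_K$, which is constant because $\cL$ is connected. The circle acts on $\cN$ continuously by diffeomorphisms, and hence smoothly \cite{BM}.

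The fixed points in $\cL$ are the constant loops $(p,\phi)\in L\times D$, and these are zeros of $\Phi_K$. A tangent vector to $\cL$ at such a point is a pair $(\xi,\psi)$, where $\xi_m\in T_pL\otimes\C$ satisfies $\xi_{-m}=\bar\xi_m$, and $\psi_m\in\C^r$ is defined for $m\geq-M$. For $m\geq1$, the $m$th mode of $d\iota(\xi,\psi)$ is the image of $(\xi_m,\psi_m)$ under the isomorphism \eqref{iso}. So the derivative of $\Phi_K$ is surjective. Its kernel is parametrized by $(\xi_0,\psi_0)\in T(L\times D)$, by the modes $1,\dots,K$ of $d\iota(\xi,\psi)$, and by $\psi_{-1},\dots,\psi_{-M}$. This gives \eqref{normal} and the dimension.
\end{proof}

\subsection{Localization}\label{loc}
Inside $\cN$, the space $\cM_k$ is cut out by algebraic conditions on finitely many modes. Put $M'=M+qk$, and let $J$ be the space of Laurent polynomials $u=\sum_{m=-M'}^{K}u_mz^m$ with coefficients in $\C^N$. Define a closed $\C^*$-invariant subvariety
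\[
Y=\{u\in J\ |\ u_m=0\text{ for }m>k,\text{ and }F(u)=O(z^{-M-1})\text{ as }z\to\infty\}.
\]
We will use the following observation twice.
\begin{itemize}
\item[$(*)$] If a Laurent series $u$ has no modes above $k$, then discarding its modes below $-M'$ does not change the modes $m\geq-M$ of $F(u)$.
\end{itemize}
This holds because the change in $F(u)$ is $O(z^{(q-1)k-M'-1})$.

Let $j:\cN\to J$ be the equivariant map that sends $(\ell,\phi)$ to the truncated Fourier series of $\iota(\ell,\phi)$.

\begin{lemma}\label{preimage}
$j^{-1}(Y)=\cM_k$.
\end{lemma}

\begin{proof}
Let $(\ell,\phi)\in\cN$ and $\gamma=\iota(\ell,\phi)$, so that $\gamma$ has no modes above $K$ and $F(\gamma)=\phi$. By $(*)$, we have $j(\ell,\phi)\in Y$ exactly when $P_{>k}\gamma=0$ and $\phi_m=0$ for $m\geq-M$. The remaining modes of $\phi$ vanish by the definition of $\cL$. So the condition says that $\phi=0$ and $\ell\in\cM_k$.
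\end{proof}

For $p\in L$, the disc $\iota(p,D)\subset J$ consists of constants and meets $Y$ only at $p$. The restriction of a class $\Theta\in H^{2c}_{S^1}(J|Y)$ to this disc therefore has the form
\[
\mu(\Theta,p)\,\hbar^{c-r}\,\tau,
\]
where $\tau\in H^{2r}(D|0)$ is the Thom class and $\mu(\Theta,p)\in\Q$. (If $c<r$ the restriction vanishes, and we set $\mu=0$.)

\begin{proposition}\label{criterion}
Let $K$ be as in Proposition \ref{model}, and let $\Theta\in H^{2c}_{S^1}(J|Y)$ with $c<NK+r(M+1)$. Then $\mu(\Theta,p)=0$ for every $p\in L$.
\end{proposition}

\begin{proof}
Pull the class $a$ of Lemma \ref{extend} back to $\cN$ by $(\ell,\phi)\mapsto\ell$. By Lemma \ref{preimage}, the class $\theta=a\cdot j^*\Theta$ is supported on the compact set $\cM_k$. Its degree $n+2c$ is less than $\dim\cN$, so $\int_\cN\theta=0$.

By the Thom isomorphism, the restriction of $j^*\Theta$ to $L\times D$ is the product of $\tau$ with a class in $H^*(L)[\hbar]$. The component of that class in $H^0(L)[\hbar]$ is $\mu\hbar^{c-r}$, where $\mu=\mu(\Theta,p)$ for any $p\in L$. The other components are killed by $a|_L\in H^n(L)$. From (E1) and \eqref{normal} we obtain
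\[
0=\int_\cN\theta=\pm\frac{\mu\,\langle a,[L]\rangle}{(K!)^N(M!)^r}\ \hbar^{\,c-NK-r(M+1)}.
\]
Since $\langle a,[L]\rangle\neq0$, it follows that $\mu=0$.
\end{proof}

\subsection{Weighted equations}
To obtain a contradiction we need a class $\Theta$ of small degree with $\mu\neq0$. Weights provide one directly.

\begin{theorem}\label{weighted}
Let $X$ be a smooth complete intersection defined by $F=(f_1,\dots,f_r)$. Suppose that for some integer weights $w_1,\dots,w_N\geq0$, each $f_b$ has weighted degree at most $d_b$, and that
\[
\kappa=\sum_i w_i-\sum_b d_b>0.
\]
Then every spin essential Lagrangian in $X$ bounds a nonconstant holomorphic disc.
\end{theorem}

\begin{proof}
Suppose that $L$ bounds no such disc. Take $k=\max w_i$, $M=0$, and $K$ as in Proposition \ref{model}. Consider the equivariant polynomial map
\[
\sigma:J\longrightarrow W=\bigoplus_{i=1}^N\ \bigoplus_{m=w_i+1}^{K}\C_m\ \oplus\ \bigoplus_{b=1}^r\ \bigoplus_{m=0}^{d_b}\C_m,
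\]
whose components are the indicated modes of the $i$th coordinate of $u$ and of $f_b(u)$. If $\sigma(u)=0$, then the $i$th coordinate of $u$ has no modes above $w_i$. Hence $f_b(u)$ has no modes above $d_b$, and so $f_b(u)=O(z^{-1})$. Thus $\sigma^{-1}(0)\subset Y$.

The pullback of the Thom class of $W$ therefore defines a class $\Theta\in H^{2c}_{S^1}(J|Y)$, with
\[
c=\dim_\C W=NK+r-\kappa<NK+r.
\]
On the disc $\iota(p,D)$, the map $\sigma$ is the inclusion of $D$ into the weight zero summand of $W$. So $\mu(\Theta,p)$ is the product of the nonzero weights of $W$,
\[
\mu(\Theta,p)=\prod_i\frac{K!}{w_i!}\ \prod_b d_b!\ \neq0 .
\]
This contradicts Proposition \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Section \ref{fiber}, the Milnor fiber is represented by a domain in the smooth hypersurface $\{f=\epsilon\}$, with the standard Liouville form. If $\kappa>0$, Theorem \ref{weighted} applies to this hypersurface, and exact Lagrangians bound no nonconstant holomorphic discs. The case $\kappa\leq0$ is Proposition \ref{torus}.
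\end{proof}

Theorem \ref{weighted} allows weights equal to zero and does not require homogeneity. It therefore reaches other singularities too. Recall that a germ in $\C^4$ is \emph{compound Du Val} if it has a hyperplane section with a simple surface singularity.

\begin{corollary}
Let $L$ be an orientable exact Lagrangian in the Milnor fiber of an isolated compound Du Val singularity. Then $L$ is a connected sum of spherical space forms and copies of $S^1\times S^2$.
\end{corollary}

\begin{proof}
The deformation class of the Milnor fiber is unchanged by a holomorphic change of coordinates \cite[Section 2]{Kea}. The germ is a one-parameter unfolding of a simple singularity $f_0(x_1,x_2,x_3)$, which we take in weighted homogeneous form, with $\kappa>0$. By versality and finite determinacy \cite{AGV}, we may assume that the germ is
\[
f_0+\sum_b g_b(x_4)\,m_b(x_1,x_2,x_3),
\]
where the $g_b$ are polynomials and the $m_b$ form a monomial basis of the Milnor algebra of $f_0$. Each $m_b$ has weighted degree at most that of the Hessian of $f_0$, which is $d-2\kappa<d$. Giving $x_4$ weight zero, we can apply Theorem \ref{weighted} to a regular level set near the origin. So $L$ is not spin essential. An orientable $3$-manifold is spin, so $L$ has no aspherical prime summand. The conclusion follows from geometrization.
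\end{proof}

\section{Uniruled complete intersections}\label{uniruled}

We now drop the weights and assume only that $X$ is $\mathbb{A}^1$-uniruled. The Thom class used in Theorem \ref{weighted} will be replaced by the fundamental class of a component of $Y$, and the number $\kappa$ by the dimension of the space of curves through a general point.

For given $k$, let $S$ be the affine variety of polynomial maps $u:\C\to X$ of degree at most $k$. Let $C_p\subset S$ be the fiber over $p$ of the evaluation map $u\mapsto u(0)$. Rescaling $z$ makes $C_p$ a cone whose vertex is the constant map. So $\dim C_p$ is upper semicontinuous in $p$, and it equals its minimum $\delta$ on a dense Zariski open subset of $X$.

A point $p$ lies on a nonconstant curve of degree at most $k$ exactly when $\dim C_p\geq1$. By uniruledness and Baire's theorem, we can fix $k$ so that $\delta\geq1$. Put $M=3qk$. For any $K\geq k$, define $J$ and $Y$ as in Section \ref{loc}; these definitions do not involve a Lagrangian.

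\begin{lemma}\label{large}
There is an irreducible component $Z$ of $Y$ that contains all constant maps to $X$ and satisfies
\[
\codim_JZ\leq NK+r(M+1)-\delta.
\]
\end{lemma}

\begin{proof}
Choose an irreducible component $S_0$ of $S$ that dominates $X$ and has dimension $n+\delta$. Let $u\in S_0$ be a smooth point at which evaluation at $z=0$ is a submersion. Choose a local holomorphic parametrization $s\mapsto u_s$ of $S_0$ by a neighborhood of $0\in\C^{n+\delta}$, with $u_0=u$.

Put $t=1/z$ and $R=\C\{t\}$. Given $s\in R^{n+\delta}$ with $s(0)$ small, and $\beta\in t^{M+1}R^r$, form the meromorphic germs
\[
v=u_{s(t)}(1/t),\qquad \tilde v=v+G(v)\beta .
\]
The germ $v$ takes values in $X$ and has a pole of order at most $k$, and $G(v)\beta=O(t^{M+1-qk})$. By Taylor's formula and the choice of $M$,
\[
F(\tilde v)=\beta+O(t^{2(M+1-qk)-qk})=O(t^{M+1}).
\]
By $(*)$, the truncation of $\tilde v$ lies in $Y$.

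Restrict $s$ and $t^{-M-1}\beta$ to be polynomials of a fixed large degree, with small coefficients. We obtain a holomorphic map $\Psi$ from a ball to $Y$. Its image lies in one irreducible component $Z$ of $Y$, and $\dim Z$ is at least the rank of $d\Psi$ at $0$. Taking $s$ constant and $\beta=0$ shows that $Z$ contains an open subset of $S_0$, and hence all of $S_0$. Since $S_0$ is closed and invariant under rescaling, it contains the constant map $u'(0)$ for each $u'\in S_0$. These points are dense in $X$, so $Z$ contains all constant maps to $X$.

It remains to estimate the rank. The image of $d\Psi$ at $0$ is the reduction modulo $t^{M'+1}R^N$ of the module
\[
\Omega=R\cdot T_uS_0+t^{M+1}G(u)R^r\ \subset\ t^{-k}R^N .
\]
The elements of $T_uS_0$ are polynomial sections of $u^*TX$. They span the fiber at $z=0$, and hence the generic fiber. So there is a vector bundle $\mathcal T$ of rank $n$ on $\C P^1$ that equals $u^*TX$ over $\C$ and has stalk $R\cdot T_uS_0$ at infinity. The elements of $T_uS_0$ are global sections of $\mathcal T$ and span its fiber at $0$. Thus $\mathcal T$ is a sum of line bundles of nonnegative degree, and
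\[
n+\deg\mathcal T=h^0(\mathcal T)\geq n+\delta .
\]

In the same way, let $\mathcal V$ be the bundle of rank $N$ that equals $\mathcal O^N$ over $\C$ and has stalk $\Omega$ at infinity. Since $dF\cdot G=I$ on $X$, the map $dF(u)$ gives an exact sequence
\[
0\to\mathcal T\to\mathcal V\to\mathcal O(-M-1)^r\to0 .
\]
Hence $\deg\mathcal V\geq\delta-r(M+1)$. Enlarging the stalk at infinity to $\Omega+t^{M'+1}R^N$ gives a bundle $\mathcal V'$ that contains both $\mathcal V$ and $\mathcal O(-M'-1)^N$. The rank of $d\Psi$ is the length of the quotient $\mathcal V'/\mathcal O(-M'-1)^N$, which is
\[
\deg\mathcal V'+N(M'+1)\ \geq\ \delta-r(M+1)+N(M'+1).
\]
As $\dim J=N(K+M'+1)$, the lemma follows.
\end{proof}

The component $Z$ is $\C^*$-invariant, because $Y$ is invariant and $\C^*$ is connected. To evaluate its class, we intersect it with a linear slice. Let $J_+\subset J$ be the span of the positive modes. For $p\in X$, define an invariant affine subspace of $J$ by
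\[
A=p+(J_+\oplus A_0\oplus A_-),\qquad A_0=G(p)\C^r,\quad A_-=\bigoplus_{m=1}^Mz^{-m}G(p)\C^r .
\]
It has dimension $NK+r(M+1)$, and it contains $C_p\subset p+J_+$.

\begin{lemma}\label{slice}
Suppose $\dim C_p=\delta$. Then $Z$ has codimension exactly $c=NK+r(M+1)-\delta$. The restriction of $[Z]$ to a small disc about $p$ in $p+A_0$ is a nonzero multiple of $\hbar^{c-r}$ times the Thom class.
\end{lemma}

\begin{proof}
Write a point of $A$ as $p+v+G(p)y$, with $v\in J_+$ and $y=\sum_{m=0}^My_mz^{-m}$. Consider the modes $0,-1,\dots,-M$ of $F(p+v+G(p)y)$ as a function of $(v,y)$. This function vanishes when $y=0$, since $F(p+v)$ is a polynomial in $z$ with constant term $F(p)=0$. Its derivative with respect to $y$ at $(0,0)$ is the identity. By the implicit function theorem, every point of $Y\cap A$ near $p$ has $y=0$. For such a point, the polynomial $F(p+v)$ is $O(z^{-M-1})$ and so vanishes. Thus $Y\cap A$ is contained in $C_p$ near $p$.

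Let $\Gamma_1,\dots,\Gamma_l$ be the irreducible components of $Z\cap A$ that pass through $p$. There is at least one, since $p\in Z$. They lie in $C_p$, so by Lemma \ref{large}
\[
\delta\ \geq\ \dim\Gamma_i\ \geq\ \dim A-\codim_JZ\ \geq\ \delta .
\]
Hence $\codim_JZ=c$, and each $\Gamma_i$ has codimension $c$ in $A$.

Remove the other components of $Z\cap A$ from $J$. On what remains of $A$, fact (E2) gives $[Z]|_A=\sum n_i[\Gamma_i]$ with all $n_i>0$. The class of $\Gamma_i$ in $A$ is the product of its class in $p+J_+$ with the Thom classes of $A_0$ and $A_-$. By (E3), the first factor restricts at $p$ to a positive multiple of $\hbar^{NK-\delta}$. The last factor restricts to $(-1)^{rM}(M!)^r\hbar^{rM}$. So the restrictions of the classes $[\Gamma_i]$ to the disc in $p+A_0$ are nonzero multiples of $\hbar^{c-r}$ times the Thom class, all of the same sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
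Suppose that $L\subset X$ is a spin essential Lagrangian that bounds no nonconstant holomorphic disc. With $k$ and $M$ as above, choose $K$ as in Proposition \ref{model}. Since $L$ is totally real of dimension $n$, a holomorphic function on $X$ that vanishes on $L$ vanishes identically. So $L$ is Zariski dense in $X$, and it contains a point $p$ with $\dim C_p=\delta$.

Let $\Theta$ be the image of $[Z]$ in $H^{2c}_{S^1}(J|Y)$. The disc $\iota(p,D)$ is a neighborhood of $p$ in $p+A_0$, so Lemma \ref{slice} gives $\mu(\Theta,p)\neq0$. On the other hand $c<NK+r(M+1)$, because $\delta\geq1$. This contradicts Proposition \ref{criterion}.
\end{proof}

\begin{remark}
The argument uses the trivialization of the normal bundle of $X$ given by $F$, both to define $\cL$ and to define $Y$. It does not cover uniruled affine varieties that are not complete intersections. It also leaves open whether the Milnor fiber of an arbitrary rational hypersurface singularity can contain an exact torus.
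\end{remark}

\end{document}
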